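\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\A{\mathbf{A}}\def\B{\mathbf{B}}\def\G{\mathbf{G}}\def\Ham{\mathbf{H}}
\def\I{\mathbf{I}}\def\M{\mathbf{M}}\def\N{\mathbf{N}}\def\P{\mathbf{P}}
\def\Sc{\mathbf{S}}\def\U{\mathbf{U}}
\def\vb{\boldsymbol{b}}\def\ve{\boldsymbol{e}}\def\vt{\boldsymbol{t}}\def\vx{\boldsymbol{x}}
\def\ind{\mathbf{1}}
\def\Draw{\textup{\texttt{Draw}}}
\def\Weigh{\textup{\texttt{Weigh}}}
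\def\Height{\textup{\texttt{Height}}}

\title{On Solving M-Matrix and H-Matrix Linear Systems\\ in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study sublinear-time solvers for linear systems $\M\vx=\vb$ that are not diagonally dominant.
We consider M-matrices, symmetric or not, and more generally H-matrices.
These are the matrices that become strictly diagonally dominant after a diagonal scaling, which the algorithm does not know.

For an $n\times n$ M-matrix with $d$ nonzero entries per row and column and condition number $\kappa$, we estimate $\vt^{\top}\M^{-1}\vb$ to constant additive error, under the natural normalization, in time $d^{O(1)}\kappa^{O(\sqrt{\log n})}$.
This is $2^{O(\sqrt{\log n}\log\log n)}=n^{o(1)}$ when $d$ and $\kappa$ are polylogarithmic.
In the same regime we prove a lower bound of $2^{\Omega(\sqrt{\log n})}$ queries, even for one entry of the inverse of a symmetric M-matrix.
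So the exponent is determined up to a factor of $\log\log n$.

The algorithm applies to any product of sparse nonnegative matrices whose subproducts have bounded spectral norm.
As a consequence, every polynomial-time adiabatic quantum computation on $q$ qubits with sparse Hamiltonians and no sign problem can be simulated classically in time $2^{O(\sqrt q\log q)}$.
The subexponential quantum advantage of Gily\'en, Hastings, and Vazirani therefore cannot be strengthened to an exponential one.
\end{abstract}

\section{Introduction}

Fast algorithms for linear systems have advanced one matrix class at a time.
Nearly-linear-time solvers were found first for symmetric diagonally dominant (SDD) matrices~\cite{ST14}, then for row or column diagonally dominant (RDD/CDD) matrices~\cite{CKK18}, and then for M-matrices~\cite{AJSS19}.
The last step works by computing a diagonal scaling that makes the matrix diagonally dominant.

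Sublinear-time solvers, which estimate one linear functional of the solution, have repeated the first two steps.
Andoni, Krauthgamer, and Pogrow~\cite{AKP19} treated SDD systems.
Kwok, Wei, and Yang~\cite{KWY25} and Feng, Li, and Peng~\cite{FLP25} treated asymmetric diagonally dominant systems.
These solvers sample terms of a Neumann series by random walks, and diagonal dominance is what keeps the weight of a sampled walk bounded.
Kwok, Wei, and Yang close their list of open directions by asking about other classes of systems.

M-matrices are the natural next class.
They describe Katz centrality, input-output models, and the resolvents of Hamiltonians without a sign problem.
The global reduction does not carry over, because the scaling at one coordinate depends on distant parts of the matrix.
Without the scaling, a few walks may carry all the relevant weight, and it is not clear how to find them.

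We show that well-conditioned sparse M-matrix and H-matrix systems can nevertheless be solved in time $n^{o(1)}$, and we nearly determine the best possible running time.
The answer, $2^{\widetilde\Theta(\sqrt{\log n})}$, lies strictly between the polylogarithmic complexity of diagonally dominant systems and the polynomial complexity of general sparse systems.

\subsection{Basic Notations}

Logarithms are to base $2$, and $n\ge2$.
We write $\|\cdot\|$ for the Euclidean norm and the spectral norm, and $|\cdot|$ for the entrywise absolute value.
Inequalities between matrices are entrywise unless written with $\succeq$.
A matrix is \emph{$d$-sparse} if every row and every column has at most $d$ nonzero entries.

\paragraph{M-Matrices and H-Matrices.}
An \emph{M-matrix} is a real square matrix with nonpositive off-diagonal entries whose eigenvalues all have positive real part.
For a matrix $\M$ with positive diagonal, the \emph{comparison matrix} $\langle\M\rangle$ has the same diagonal as $\M$ and off-diagonal entries $-|\M(i,j)|$.
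We call $\M$ an \emph{H-matrix} if $\langle\M\rangle$ is an M-matrix.
Equivalently, scaling the columns of $\M$ by suitable positive numbers makes it strictly RDD~\cite{BP94}.
Every M-matrix is an H-matrix with $\langle\M\rangle=\M$.

\subsection{Problem Formulation}

We are given a $d$-sparse H-matrix $\M\in\R^{n\times n}$ and nonzero vectors $\vb,\vt\in\R^n$.
The goal is to estimate $\vt^{\top}\vx^{\ast}$, where $\vx^{\ast}:=\M^{-1}\vb$.
We assume that the diagonal entries of $\M$ lie in $(0,1]$, and that the algorithm knows $n$, $d$, and a number
\[
\kappa\ge\max\big(2,\|\langle\M\rangle^{-1}\|\big).
\]
If the largest diagonal entry is $1$, then $\|\langle\M\rangle\|\ge1$.
So $\kappa$ may be any upper bound, at least $2$, on the ordinary condition number of $\langle\M\rangle$.

Arithmetic on reals has unit cost, and the input is accessed as follows.
\begin{itemize}
\item A row or column query returns the nonzero entries of that row or column in $O(d)$ time.
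\item We have \emph{sample and query access} to $\vb$ and $\vt$. For $\vb$, this means that $\|\vb\|$ is known, and that in $O(1)$ time we can read an entry or draw an index $i$ with probability $\vb(i)^2/\|\vb\|^2$.
\end{itemize}
The second kind of access is trivial for canonical unit vectors $\ve_i$, so estimating one entry of $\M^{-1}$ is a special case.

We allow absolute error $\eps\|\vt\|\|\vb\|$.
This is the error measure usual for quantum linear system algorithms~\cite{HHL09}.
For sparse $\vb$ it also yields the $\ell_\infty$ guarantee of~\cite{AKP19}, since $\|\vb\|\le\sqrt{\|\vb\|_0}\,\|\M\|_\infty\|\vx^{\ast}\|_\infty$.

\subsection{Previous Work beyond Diagonal Dominance}

A truncated Neumann series can be expanded in full, which costs $d^{O(\kappa\log(\kappa/\eps))}$.
For symmetric matrices, polynomial approximation replaces $\kappa$ by $\sqrt\kappa$ in the exponent; see~\cite{GLG22} for this approach to matrix functions.
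Both bounds exceed $n$ once $\kappa\ge\log^2n$.
For general sparse matrices, $n^{\Omega(1)}$ classical queries are needed at polylogarithmic condition number~\cite{GL24}.

In the absence of signs, the known lower bounds come from quantum complexity.
Hastings~\cite{Has21} showed a superpolynomial oracle separation between adiabatic computation with no sign problem and classical computation.
Gily\'en, Hastings, and Vazirani~\cite{GHV21} raised the classical lower bound to $2^{q^{1/5-o(1)}}$ on $q$ qubits, where the dimension is $n=2^q$.
We know of no earlier upper bound of the form $n^{o(1)}$, either for that problem or for M-matrix systems with arbitrary polylogarithmic $d$ and $\kappa$.

\subsection{Main Results}

Our main result is the following solver.

\begin{theorem}\label{thm:solver}
Suppose that $\M$ is a $d$-sparse H-matrix as above and $0<\eps\le1/2$.
There is a randomized algorithm that computes $\hat x$ with $\Pr\{|\hat x-\vt^{\top}\vx^{\ast}|\le\eps\|\vt\|\|\vb\|\}\ge3/4$ in time
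\[
d^{O(1)}\,\eps^{-2}\,\big(\kappa\log(1/\eps)\big)^{O(\sqrt{\log n})}.
\]
\end{theorem}

When $d$, $\kappa$, and $1/\eps$ are $\polylog(n)$, the time is $2^{O(\sqrt{\log n}\log\log n)}$.
It remains $n^{o(1)}$ whenever $d,1/\eps\le n^{o(1)}$ and $\kappa\log(1/\eps)\le2^{o(\sqrt{\log n})}$.
The next theorem shows that the term $\sqrt{\log n}$ is necessary.

\begin{theorem}\label{thm:lower}
For every large $n$ there is a family of symmetric $n\times n$ M-matrices with largest diagonal entry $1$, sparsity $O(\log^2n)$, and condition number $O(\log^2n)$ with the following property.
Every randomized algorithm that estimates $\M^{-1}(1,1)$ with probability at least $3/4$, within absolute error $1$ or within relative error $1/3$, makes $2^{\Omega(\sqrt{\log n})}$ queries on some member of the family.
\end{theorem}

Theorem~\ref{thm:solver} follows from a statement about matrix products.
For matrices $\A_1,\dots,\A_T\in\R^{n\times n}$ and a \emph{path} $\sigma=(x_0,\dots,x_T)\in[n]^{T+1}$, put
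\[
\val(\sigma):=\vt(x_0)\,\A_1(x_0,x_1)\cdots\A_T(x_{T-1},x_T)\,\vb(x_T).
\]
These values sum to $\vt^{\top}\A_1\cdots\A_T\vb$.

\begin{theorem}\label{thm:product}
Suppose that we have row and column access to $d$-sparse matrices $\A_1,\dots,\A_T$, sample and query access to unit vectors $\vt,\vb$, and a number $C\ge1$ with
\[
\big\|\,|\A_i|\,|\A_{i+1}|\cdots|\A_j|\,\big\|\le C\qquad\text{for all }i\le j.
\]
Let $\nu:=\sqrt{\log n}+\log C$.
There is a randomized procedure, running in time $d^{O(1)}(2T)^{O(\nu)}$, that returns a path $\hat\sigma$ and a number $Z$ such that
\[
\E\big[Z\,\ind\{\hat\sigma=\sigma\}\big]=\val(\sigma)\ \text{ for every path }\sigma,
\qquad\text{and}\qquad \E[Z^2]\le2^{O(\nu)}.
\]
If all inputs are nonnegative, then $Z\ge0$.
\end{theorem}

\subsection{Connections to Katz Centrality and Stoquastic Hamiltonians}

Let $\A$ be the adjacency matrix of an undirected graph with maximum degree $\Delta$.
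The Katz index of a pair $(u,v)$ is $\sum_{k\ge0}\alpha^k\A^k(u,v)$, which converges for $0<\alpha<1/\|\A\|$.
The matrix $\I-\alpha\A$ is diagonally dominant only for $\alpha\le1/\Delta$, although $\|\A\|$ can be as small as $\sqrt\Delta$.
Theorem~\ref{thm:solver} with $\kappa=1/\gamma$ removes this restriction.

\begin{corollary}
If $0<\alpha\le(1-\gamma)/\|\A\|$ for a given $\gamma\in(0,1/2]$, then the Katz index of any pair can be estimated within $\eps\le1/2$, with probability at least $3/4$, in time $\Delta^{O(1)}\eps^{-2}(\gamma^{-1}\log(1/\eps))^{O(\sqrt{\log n})}$.
\end{corollary}

A real symmetric matrix is \emph{stoquastic}, or has no sign problem, if its off-diagonal entries are nonpositive.
An adiabatic computation follows the ground state along a path of Hamiltonians and measures it at the end.

\begin{theorem}\label{thm:adiabatic}
Let $\Ham(s)$, $s\in[0,1]$, be $d$-sparse stoquastic matrices of dimension $2^q$, given by row queries.
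Suppose that $\|\Ham(s)\|\le1$, that $\|\Ham(s)-\Ham(s')\|\le\beta|s-s'|$, and that the two smallest eigenvalues of each $\Ham(s)$ differ by at least $\gamma$, for given $\beta\ge1$ and $\gamma\in(0,1]$.
Suppose also that we have sample and query access to the ground state of $\Ham(0)$.
Then a classical algorithm samples the measurement distribution of the ground state of $\Ham(1)$, within total variation distance $\eps\le1/2$, in time
\[
d^{O(1)}\big(\beta/(\gamma\eps)\big)^{O(\sqrt q)}.
\]
\end{theorem}

For $d,\beta,1/\gamma,1/\eps\le\poly(q)$ this is $2^{O(\sqrt q\log q)}$.
So no construction can raise the exponent $1/5$ of~\cite{GHV21} above $1/2$.

\subsection{Technical Overview}

Consider a product of nonnegative matrices with norm at most $1$, and write $w(\sigma)$ for the weight of a path from $x$ to $y$.
Suppose that we can sample $\sigma$ from $x$ with probability $p_x(\sigma)$, and backward from $y$ with probability $p_y(\sigma)$.
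We call the largest value of
\[
\frac{w(\sigma)}{p_x(\sigma)}\cdot\frac{w(\sigma)}{p_y(\sigma)}
\]
the \emph{loss}.
If the loss is small, then combining the two directions gives an estimator of small variance.
This observation is due to Stahlke~\cite{Sta14}.
The singular vectors of the product give samplers of loss at most $1$, but we cannot compute them locally.

Concatenating two samplers doubles the length of the paths and squares the loss.
Our main lemma undoes the squaring: it reduces a loss of $2^{20\mu}$ to $2^{10\mu}$ and increases the cost by a factor of $2^{O(\mu)}$, provided that $\mu\gtrsim\sqrt{\log n}$.
We alternate the two operations $\log T$ times.

To reduce the loss, we give each vertex a height $\phi$, initially $1$.
The score of $\sigma$ at $x$ is $w(\sigma)\phi(y)/p_x(\sigma)$.
If $\sigma$ has loss above $K^2$, then at one of its ends, say $x$, its score exceeds $K\phi(x)$.
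There are now two cases.
If such scores are rare at $x$, then taking the best of a few samples makes $\sigma$ more likely by a constant factor.
If they are common, then sampling finds one, and we raise $\phi(x)$ by a factor of about $K$.
The norm bound keeps the heights below about $\sqrt n$, so the second case occurs $O(\log n/\log K)$ times.
The first case is needed $O(\log K)$ times.
Each round multiplies the cost by a constant, and $\log K=\Theta(\sqrt{\log n})$ balances the two counts.

This argument does not need the heights to converge to a valid scaling, and it treats every path separately.
We implement it with random importance weights, so that no probability has to be computed.

For the lower bound, we hide the relevant part of the matrix at the far end of a long layered graph.
As in~\cite{Has21,GHV21}, nested trees are attached to mislead the algorithm.
Our trees have $r$ different heights, and a counting argument shows that each height halves the number of branches that the algorithm can extend.
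The graph has $2^{O(r^2)}$ vertices.

\subsection{Future Directions}

The upper bound has a factor of $\log\kappa$ in the exponent that the lower bound lacks.
We do not know whether it is needed, or whether time $n^{o(1)}$ is possible for all $\kappa=n^{o(1)}$.
The constants in our exponent are large, and we have not tried to reduce them.
It would also be interesting to replace the spectral norm by other $p$-norms, in the spirit of the $p$-norm gaps of~\cite{KWY25}.

\subsection{Paper Organization}

Section~\ref{sec:prelim} contains two elementary lemmas and Section~\ref{sec:related} discusses further related work.
Section~\ref{sec:samplers} defines two-way samplers, and Section~\ref{sec:loss} proves the main lemma.
Section~\ref{sec:products} proves Theorems~\ref{thm:product} and~\ref{thm:solver}.
Sections~\ref{sec:lower} and~\ref{sec:stoquastic} prove Theorems~\ref{thm:lower} and~\ref{thm:adiabatic}.

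\section{Preliminaries}\label{sec:prelim}

We often use that $|\A|\le\B$ implies $\|\A\|\le\|\B\|$.
For our H-matrix $\M$, put $\P:=\I-\M$.
The diagonal of $\P$ is nonnegative, so $|\P|=\I-\langle\M\rangle$, and $\P$ is $d$-sparse.
The spectral radius of $|\P|$ is an eigenvalue of $|\P|$ by the Perron--Frobenius theorem, so it is less than $1$.
Hence $\M^{-1}=\sum_{k\ge0}\P^k$.

\begin{lemma}\label{lem:truncation}
We have $\big\||\P|^k\big\|\le\kappa$ for all $k\ge0$, and $\big\|\sum_{k\ge T}\P^k\big\|\le2\kappa\,(1+\frac1{2\kappa})^{-T}$ for all $T\ge0$.
\end{lemma}

\begin{proof}
Let $\G:=\sum_{k\ge0}|\P|^k=\langle\M\rangle^{-1}$.
The first claim follows from $|\P|^k\le\G$.
For the second, note that $(|\P|\G)^j\G=\sum_k\binom kj|\P|^k$ and $|\P|\G\le\G$.
With $\eta:=1/(2\kappa)$, the matrix
\[
\sum_{k\ge0}(1+\eta)^k|\P|^k=\sum_{j\ge0}\eta^j(|\P|\G)^j\G
\]
therefore has norm at most $2\kappa$.
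It dominates $(1+\eta)^T\big|\sum_{k\ge T}\P^k\big|$.
\end{proof}

The second lemma is the standard analysis of importance resampling.

\begin{lemma}\label{lem:resample}
Let $(\hat\sigma,Z)$ be a random pair with $Z\ge0$ and $\theta:=\E[Z]>0$.
Draw $R$ independent copies and output $\hat\sigma_i$ with probability proportional to $Z_i$, or anything if all $Z_i$ vanish.
The output is within total variation distance $\sqrt{\E[Z^2]/R}\,/\theta$ of the distribution $\sigma\mapsto\E[Z\ind\{\hat\sigma=\sigma\}]/\theta$.
\end{lemma}

\begin{proof}
Fix a set $\mathcal S$.
Given the copies, the probability that the output lies in $\mathcal S$ differs from $\sum_iZ_i\ind\{\hat\sigma_i\in\mathcal S\}/(R\theta)$ by at most $|1-\sum_iZ_i/(R\theta)|$.
Take expectations and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Other Related Work}\label{sec:related}

Local algorithms for PageRank and effective resistance have improved considerably since~\cite{KWY25}; see~\cite{CWY26,LXYZ26}.
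Those systems are diagonally dominant.
Stoquastic Hamiltonians can be simulated in polynomial time under extra assumptions, such as frustration-freeness~\cite{BT09} or access to a guiding state that is comparable to the ground state entry by entry~\cite{Bra15}.
In our language, these assumptions supply the scaling.

Several ingredients of our algorithm are known.
The final estimator is a variant of Stahlke's~\cite{Sta14}, and combines two directions as in multiple importance sampling~\cite{VG95}.
Stahlke assumes a sampler for each factor, and the losses multiply along the product.
Random importance weights, and runs with a planted sample, come from sequential Monte Carlo~\cite{LC98,ADH10}.
Selecting among several trials is the ``go with the winners'' idea~\cite{AV94}.
Alternating squaring with a repair step follows the pattern of~\cite{PS14}.
Our heights resemble the levels in peeling algorithms for low-outdegree orientations~\cite{BE10}, for which a different $\sqrt{\log n}$ tradeoff is known in parallel computation~\cite{GLM19}.
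The new ingredient is Lemma~\ref{lem:reduce}, which reduces the loss using only a bound on the spectral norm.
The layered graph in our lower bound descends from the glued trees of~\cite{CCD03}.

\section{Two-Way Samplers}\label{sec:samplers}

Let $G$ be a finite bipartite multigraph with $n$ vertices on each side and positive edge weights $w$.
Let $\A_G$ be its symmetric $2n\times2n$ adjacency matrix, in which the weights of parallel edges are added.
For an edge $\sigma$ at a vertex $z$, we write $z^\sigma$ for its other end.
Different calls to randomized procedures always use independent randomness, and all outputs take finitely many values.

\begin{definition}
A \emph{two-way sampler} for $G$ consists of two randomized procedures.
\begin{itemize}
\item $\Draw(z)$ returns a pair $(\hat\sigma,W)$. Either $\hat\sigma$ is an edge at $z$ and $W>0$, or the pair is $(\bot,0)$.
\item $\Weigh(z,\sigma)$ returns a positive number, for any edge $\sigma$ at $z$.
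\end{itemize}
For every vertex $z$, every edge $\sigma$ at $z$, and every function $f$, they must satisfy
\begin{equation}\label{eqn:proper}
\E\big[\ind\{\hat\sigma=\sigma\}\,W f(W)\big]=w(\sigma)\,\E\big[f(\Weigh(z,\sigma))\big].
\end{equation}
The \emph{loss} of the sampler is the maximum, over edges $\sigma$ with ends $x,y$, of
\[
\E[\Weigh(x,\sigma)]\cdot\E[\Weigh(y,\sigma)].
\]
Its \emph{cost} is the worst-case time of one call.
\end{definition}

If $\Draw(z)$ picks $\sigma$ with a known probability $p_z(\sigma)$, then both procedures can use the weight $w(\sigma)/p_z(\sigma)$.
This recovers the loss of the technical overview.
Taking $f\equiv1$ in \eqref{eqn:proper} shows that $W\ind\{\hat\sigma=\sigma\}$ always has mean $w(\sigma)$.

In the setting of Theorem~\ref{thm:product}, define a multigraph $G_{i,j}$ for $0\le i<j\le T$.
Both sides are copies of $[n]$.
Every sequence $\sigma=(x_i,\dots,x_j)$ with
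\[
w(\sigma):=\prod_{k=i+1}^{j}|\A_k(x_{k-1},x_k)|>0
\]
is an edge from $x_i$ on the left to $x_j$ on the right.
Then $\|\A_{G_{i,j}}\|=\big\||\A_{i+1}|\cdots|\A_j|\big\|\le C$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $G_{i,i+1}$ has a two-way sampler of loss at most $(dC)^2$ and cost $O(d)$.
\item Let $i<j<k$. Samplers for $G_{i,j}$ and $G_{j,k}$ of loss at most $\Lambda$ give a sampler for $G_{i,k}$ of loss at most $\Lambda^2$. Each call to it makes at most one call to each given sampler.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use a row or column query to pick one of the $d_z\le d$ edges at $z$ uniformly.
Both procedures use the weight $d_zw(\sigma)\le dC$.
If $d_z=0$, return $(\bot,0)$.

For (2), an edge of $G_{i,k}$ is a unique concatenation of an edge of $G_{i,j}$ and an edge of $G_{j,k}$.
To draw from $z$, draw the part adjacent to $z$, then draw the other part from the vertex reached, and multiply the two weights.
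Return $(\bot,0)$ if either draw does.
To weigh an edge from $z$, weigh its two parts in the same direction and multiply.
Applying \eqref{eqn:proper} to each part in turn proves \eqref{eqn:proper} for the result.
By independence the expected weights multiply, which gives the bound on the loss.
\end{proof}

\section{Reducing the Loss}\label{sec:loss}

Throughout this section, $\|\A_G\|\le C$ with $C\ge1$, and
\[
\mu_0:=\big\lceil\sqrt{\log(2n)}+\log C\big\rceil+46 .
\]

\begin{lemma}\label{lem:reduce}
Let $\mu\ge\mu_0$ be an integer.
A two-way sampler for $G$ of loss at most $2^{20\mu}$ can be turned into one of loss at most $2^{10\mu}$, at $2^{O(\mu)}$ times the cost.
\end{lemma}

\subsection{Description of the Algorithm}

We define procedures $\Draw_k$, $\Weigh_k$, and $\Height_k$ for $k=0,\dots,22\mu$.
At $k=0$, the first two are the given sampler, and $\Height_0(z):=1$.

A \emph{$k$-probe} at $z$ runs $(\hat\sigma,W)\gets\Draw_k(z)$ and computes the \emph{score}
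\[
Y:=W\cdot\Height_k(z^{\hat\sigma}),
\]
with $Y:=0$ if $\hat\sigma=\bot$.
In a list of scores, the \emph{winner} is the largest one, with ties broken uniformly at random.
\emph{Round $k$} defines the next three procedures as follows.

\begin{description}
\item[$\Draw_{k+1}(z)$.]
Make $32$ $k$-probes at $z$.
Select the winner with probability $33/64$, and each other probe with probability $1/64$.
If the selected probe drew $(\hat\sigma,W)$, return $(\hat\sigma,\frac2{33}W)$ if it is the winner, and $(\hat\sigma,2W)$ otherwise.

\item[$\Weigh_{k+1}(z,\sigma)$.]
Compute $W\gets\Weigh_k(z,\sigma)$ and the score $Y\gets W\cdot\Height_k(z^\sigma)$.
Make $31$ $k$-probes at $z$.
Return $\frac2{33}W$ if $Y$ is the winner among the $32$ scores, and $2W$ otherwise.

\item[$\Height_{k+1}(z)$.]
Make $2^{12}$ $k$-probes at $z$, and let $Y_{\max}$ be their largest score.
Return
\[
\max\big(\Height_k(z),\ Y_{\max}/(2^{12}C)\big).
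\]
\end{description}

Each of these makes fewer than $2^{14}$ calls to procedures of index $k$.
So the procedures of index $22\mu$ cost $2^{O(\mu)}$ times as much as the given sampler.

\begin{lemma}\label{lem:valid}
For every $k$, the pair $(\Draw_k,\Weigh_k)$ is a two-way sampler for $G$.
\end{lemma}

\begin{proof}
We use induction on $k$.
In $\Draw_{k+1}(z)$, let probe $i$ draw $(\hat\sigma_i,W_i)$, and let $\pi_i$ be its selection probability.
If selected, it is returned with weight $W_i/(32\pi_i)$.
The left side of \eqref{eqn:proper} is therefore
\[
\sum_{i=1}^{32}\E\Big[\pi_i\,\ind\{\hat\sigma_i=\sigma\}\frac{W_i}{32\pi_i}f\Big(\frac{W_i}{32\pi_i}\Big)\Big]
=\E\Big[\ind\{\hat\sigma_1=\sigma\}\,W_1f\Big(\frac{W_1}{32\pi_1}\Big)\Big],
\]
by symmetry among the probes.
Condition on the other $31$ probes, on the tie-breaking order, and on the value of $\Height_k(z^\sigma)$ that the first probe would use if it drew $\sigma$.
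These are independent of $(\hat\sigma_1,W_1)$.
Given them, $\pi_1$ is a function of $W_1$ on the event $\hat\sigma_1=\sigma$.
By the induction hypothesis, the last expression equals $w(\sigma)\E[f(W/(32\pi_1))]$ with $W=\Weigh_k(z,\sigma)$ in place of $W_1$.
This is $w(\sigma)\E[f(\Weigh_{k+1}(z,\sigma))]$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduce}}

The following deterministic quantities are used only in the analysis.
Let $\phi_k(z)$ be the largest number $a$ with
\[
\Pr\{\Height_k(z)\ge a\}\ge31/32 .
\]
Then $\phi_0(z)=1$, and $\phi_k(z)$ is nondecreasing in $k$.
Put $K:=2^{12+\mu}C$, so that $K\le2^{2\mu}$.
We say that $z$ is \emph{raised} in round $k$ if the score $Y$ of a $k$-probe at $z$ satisfies
\[
\Pr\{Y\ge K\phi_k(z)\}\ge2^{-10}.
\]

\begin{lemma}\label{lem:raised}
Each vertex is raised in at most $\mu$ of the rounds $0,\dots,22\mu-1$.
\end{lemma}

\begin{proof}
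Suppose that $z$ is raised in round $k$.
In $\Height_{k+1}(z)$, we have $Y_{\max}\ge K\phi_k(z)$ except with probability $(1-2^{-10})^{2^{12}}\le e^{-4}<1/32$.
Hence $\phi_{k+1}(z)\ge2^\mu\phi_k(z)$.

To bound the heights from above, let $\boldsymbol h_k(z):=\E[\Height_k(z)]$.
By \eqref{eqn:proper} with $f\equiv1$, a $k$-probe at $z$ has expected score
\[
\sum_{\sigma\text{ at }z}w(\sigma)\,\boldsymbol h_k(z^\sigma)=(\A_G\boldsymbol h_k)(z).
\]
Bounding each maximum by a sum gives $\boldsymbol h_{k+1}\le\boldsymbol h_k+\A_G\boldsymbol h_k/C$.
So $\|\boldsymbol h_k\|\le2^k\sqrt{2n}$, and Markov's inequality gives $\phi_k(z)\le2^{k+1}\sqrt{2n}$.
The number of rounds in which $z$ is raised is thus at most
\[
\frac{22\mu+1+\frac12\log(2n)}{\mu}\le23+\frac\mu2\le\mu .\qedhere
\]
\end{proof}

Fix an edge $\sigma$ with ends $x,y$, and let $V_k:=\E[\Weigh_k(x,\sigma)]\cdot\E[\Weigh_k(y,\sigma)]$.

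\begin{lemma}\label{lem:progress}
In every round, $V_{k+1}\le4V_k$.
If neither $x$ nor $y$ is raised in round $k$, then $V_{k+1}\le\frac12V_k+4K^2$.
\end{lemma}

\begin{proof}
Run $\Weigh_{k+1}(x,\sigma)$ and $\Weigh_{k+1}(y,\sigma)$ independently, and let $W_x,W_y$ be the values of $\Weigh_k$ computed in their first steps.
Each is multiplied by at most $2$, which proves the first claim.

For the second claim, condition on $W_x$ and $W_y$.
If $W_xW_y<K^2$, then the product of the outputs is below $4K^2$.
Otherwise at least one of
\[
W_x\,\phi_k(y)\ge K\phi_k(x),\qquad W_y\,\phi_k(x)\ge K\phi_k(y)
\]
holds, since the reverse inequalities multiply to $W_xW_y<K^2$.
By symmetry, assume the first.

With probability at least $31/32$, the call $\Height_k(y)$ returns at least $\phi_k(y)$, and then the score of $\sigma$ at $x$ is at least $K\phi_k(x)$.
Since $x$ is not raised, all $31$ probes score less than $K\phi_k(x)$ with probability at least $1-31\cdot2^{-10}>31/32$.
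So $\sigma$ is the winner with probability at least $15/16$.
The expected multiplier of $W_x$ is then at most $\frac2{33}+\frac2{16}<\frac14$, and the multiplier of $W_y$ is at most $2$.
The conditional expectation of the product is at most $\frac12W_xW_y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
By Lemma~\ref{lem:raised}, there are at most $2\mu$ rounds in which $x$ or $y$ is raised.
At least $20\mu$ rounds therefore satisfy the second bound of Lemma~\ref{lem:progress}.
Unrolling the recurrence gives
\[
V_{22\mu}\le4^{2\mu}\big(2^{-20\mu}V_0+8K^2\big)\le2^{4\mu}\big(1+2^{4\mu+3}\big)\le2^{10\mu}.
\]
This holds for every edge.
By Lemma~\ref{lem:valid}, $(\Draw_{22\mu},\Weigh_{22\mu})$ is the required sampler.
\end{proof}

\section{Matrix Products and Linear Systems}\label{sec:products}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $\Lambda:=2^{10\mu_0}$, and note that $\mu_0=O(\nu)$.
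We first build a sampler of loss at most $\Lambda$ for $G_{0,T}$.

For a single factor, start from Lemma~\ref{lem:basic}(1).
Let $a\ge0$ be the least integer with $(dC)^2\le2^{20\cdot2^a\mu_0}$.
Apply Lemma~\ref{lem:reduce} with $\mu=2^a\mu_0,2^{a-1}\mu_0,\dots,\mu_0$ in turn.
These values sum to $O(\mu_0+\log d)$, so we obtain loss at most $\Lambda$ at cost $d^{O(1)}2^{O(\mu_0)}$.

For a longer interval, split it as evenly as possible and recurse.
Concatenating the two samplers by Lemma~\ref{lem:basic}(2) gives loss at most $\Lambda^2$.
Lemma~\ref{lem:reduce} with $\mu=\mu_0$ restores loss at most $\Lambda$.
Each of the $\lceil\log T\rceil$ levels multiplies the cost by $2^{O(\mu_0)}$, and handling paths adds a factor of $O(T)$.
The final cost is $d^{O(1)}(2T)^{O(\nu)}$.

The estimator flips a fair coin.
\begin{itemize}
\item On heads, it samples a left vertex $x$ with probability $\vt(x)^2$ and runs $(\hat\sigma,W)\gets\Draw(x)$. With $y$ the right end of $\hat\sigma$, it then runs $W'\gets\Weigh(y,\hat\sigma)$.
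\item On tails, it samples a right vertex $y$ with probability $\vb(y)^2$ and runs $(\hat\sigma,W')\gets\Draw(y)$. With $x$ the left end of $\hat\sigma$, it then runs $W\gets\Weigh(x,\hat\sigma)$.
\end{itemize}
If the draw fails or $\val(\hat\sigma)=0$, it returns $Z:=0$ with an arbitrary path.
Otherwise it returns $\hat\sigma$ and
\[
Z:=\operatorname{sgn}(\val(\hat\sigma))\cdot\frac{2FF'}{F+F'},
\qquad\text{where}\quad
F:=W\,\frac{|\vb(y)|}{|\vt(x)|},\quad F':=W'\,\frac{|\vt(x)|}{|\vb(y)|}.
\]

Fix a path $\sigma$ from $x$ to $y$ with $\val(\sigma)\ne0$, so that $|\val(\sigma)|=|\vt(x)|w(\sigma)|\vb(y)|$.
Let $\E_\sigma$ denote expectation when $W=\Weigh(x,\sigma)$ and $W'=\Weigh(y,\sigma)$ are independent.
For any function $g$ of $(W,W')$, identity \eqref{eqn:proper} shows that heads and tails contribute
\[
\val(\sigma)\,\E_\sigma\Big[\frac{F'}{F+F'}\,g\Big]
\qquad\text{and}\qquad
\val(\sigma)\,\E_\sigma\Big[\frac{F}{F+F'}\,g\Big]
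\]
to $\E[Zg\,\ind\{\hat\sigma=\sigma\}]$.
Their sum is $\val(\sigma)\E_\sigma[g]$.
Taking $g\equiv1$ proves the first claim.

Next take $g=Z$, and use $|Z|\le\sqrt{FF'}=\sqrt{WW'}$.
By Jensen's inequality and the bound on the loss,
\[
\E[Z^2]\le\sum_\sigma|\val(\sigma)|\,\E_\sigma\big[\sqrt{WW'}\big]
\le\sqrt\Lambda\;|\vt|^{\top}|\A_1|\cdots|\A_T|\,|\vb|\le C\sqrt\Lambda=2^{O(\nu)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
We may assume that $\|\vt\|=\|\vb\|=1$.
By Lemma~\ref{lem:truncation}, some $T=O(\kappa\log(\kappa/\eps))$ makes $\sum_{k<T}\vt^{\top}\P^k\vb$ differ from $\vt^{\top}\vx^{\ast}$ by at most $\eps/2$.
Note that $2T\le(\kappa\log(1/\eps))^{O(1)}$.

If $\log\kappa>\sqrt{\log n}$, then $n\le\kappa^{\sqrt{\log n}}$.
In this case we compute the sum directly in $O(Tdn)$ time, which is within the stated bound.

Otherwise, choose $k\in\{0,\dots,T-1\}$ uniformly.
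Apply Theorem~\ref{thm:product} to $k$ copies of $\P$, or to the single matrix $\I$ if $k=0$.
Lemma~\ref{lem:truncation} allows $C=\kappa$, so $\nu=O(\sqrt{\log n})$.
The variable $TZ$ has mean $\sum_{k<T}\vt^{\top}\P^k\vb$ and second moment at most $T^22^{O(\nu)}$.
By Chebyshev's inequality, the average of $T^22^{O(\nu)}\eps^{-2}$ copies is within $\eps/2$ of the mean with probability at least $3/4$.
\end{proof}

\section{A Lower Bound for Symmetric M-Matrices}\label{sec:lower}

\subsection{The Hard Instances}

Let $r:=\lfloor c_0\sqrt{\log n}\rfloor$ for a small constant $c_0>0$, and put
\[
p:=\frac{\ln r}{r},\qquad \ell:=\Big\lceil\frac{16}p\Big\rceil,\qquad L:=2r+r\ell+1,\qquad D:=100r^2,\qquad c:=4D .
\]
Let $m_\infty:=R_r:=17D-1$.
For $j=r,\dots,1$, let $m_j:=\lceil pR_j\rceil$ and $R_{j-1}:=R_j+m_j$.
Finally let $\Delta:=R_0$.
Since $m_j\le2pR_j$, we have $\Delta\le17D(1+2p)^r\le17Dr^2$, and hence $\sqrt\Delta\le c/9$.

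\paragraph{The Core.}
The core has layers $X_0,\dots,X_L$, with $|X_i|=16^i$ and $X_0=\{u\}$.
For each $i<L$, give every vertex of $X_i$ exactly $16D$ half-edges and every vertex of $X_{i+1}$ exactly $D$ half-edges.
Join these by a uniformly random perfect matching, allowing parallel edges.

\paragraph{The Trees.}
Let $\mathcal T_0$ be a single vertex.
For $h\ge1$, the root of $\mathcal T_h$ has $\Delta$ children: for each \emph{label} $j\in\{1,\dots,r,\infty\}$, it has $m_j$ children that are roots of copies of $\mathcal T_{\min(h-1,\,j\ell)}$.
To every core vertex and for every $j\in\{1,\dots,r\}$, attach $m_j$ copies of $\mathcal T_{j\ell}$ by an edge to their roots.

All non-leaf tree vertices and all core vertices outside $X_0\cup X_L$ have degree $\Delta+1$.
Since $r\ell=O(r^2/\log r)$, the graph has $2^{O(r^2)}$ vertices, which is at most $\sqrt n$ if $c_0$ is small.
Add isolated vertices to reach $n$.
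Give $u$ the index $1$, and assign the other indices uniformly at random.

\paragraph{The Matrices.}
Write the adjacency matrix $\A$ in blocks: $\A_{\rm c}$ on the core, $\A_{\rm t}$ on the other vertices, and $\B$ between them.
Then $\|\B\|\le\sqrt\Delta$.
Also $\|\A_{\rm t}\|\le2\sqrt\Delta$, because $\A_{\rm t}$ describes a forest with at most $\Delta$ children per vertex.
So $\lambda\I-\A_{\rm t}\succeq c\I$ for all $\lambda\ge2c$.

Different core vertices carry disjoint and identical sets of trees.
Thus $\B(\lambda\I-\A_{\rm t})^{-1}\B^{\top}=s(\lambda)\I$ for a continuous function $s$ with $0\le s(\lambda)\le\Delta/c\le c$.
Fix $\lambda\in[2c,3c]$ with $\lambda-s(\lambda)=2c$.
With $\boldsymbol\Pi$ the coordinate projection onto $X_L$, define
\[
\M_\theta:=\frac1\lambda\Big(\lambda\I-\A-c\,\ve_u\ve_u^{\top}-c(1-\theta)\boldsymbol\Pi\Big),
\qquad\theta\in\Big\{\frac1L,\frac1{4L}\Big\}.
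\]
The two matrices differ only in the diagonal entries on $X_L$.

\begin{lemma}\label{lem:spectrum}
$\M_\theta$ is a symmetric M-matrix with largest diagonal entry $1$ and condition number $O(L^2)$.
Moreover, $\M_\theta^{-1}(u,u)=\frac\lambda c\big(L+\frac1\theta\big)$.
\end{lemma}

\begin{proof}
The Schur complement of $\lambda\M_\theta$ onto the core is
\[
\Sc=2c\I-\A_{\rm c}-c\,\ve_u\ve_u^{\top}-c(1-\theta)\boldsymbol\Pi .
\]
Let $\N$ be the matrix of the quadratic form $\sum_{i<L}(a_i-a_{i+1})^2+\theta a_L^2$.
This is a path of unit resistors, grounded through a resistor $1/\theta$, so $\N^{-1}(i,i)=L-i+1/\theta$.
In particular, $\|\N^{-1}\|\le\operatorname{tr}\N^{-1}\le10L^2$.

The normalized indicator vectors of the layers span an invariant subspace of $\Sc$, on which $\Sc$ acts as $c\N$.
Hence $\Sc^{-1}(u,u)=(L+1/\theta)/c$, once $\Sc$ is known to be invertible.
The block of $\A_{\rm c}$ between consecutive layers has norm $\sqrt{16D\cdot D}=c$.
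For any vector $\boldsymbol z$ on the core, putting $a_i:=\|\boldsymbol z|_{X_i}\|$ therefore gives
\[
\boldsymbol z^{\top}\Sc\boldsymbol z\ge c\,\boldsymbol a^{\top}\N\boldsymbol a\ge\frac{c\,\|\boldsymbol z\|^2}{10L^2}.
\]
So $\M_\theta$ is positive definite, and thus an M-matrix.

Let $\U:=[\,\I,\ \B(\lambda\I-\A_{\rm t})^{-1}]$, which has norm at most $2$.
Block inversion gives
\[
(\lambda\M_\theta)^{-1}=\U^{\top}\Sc^{-1}\U+\operatorname{diag}\big(\mathbf 0,(\lambda\I-\A_{\rm t})^{-1}\big).
\]
This yields the formula for $\M_\theta^{-1}(u,u)$ and the bound $\|\M_\theta^{-1}\|=O(L^2)$.
Finally, $\I-\M_\theta$ is symmetric and nonnegative with largest eigenvalue below $1$, so $\|\M_\theta\|\le2$.
\end{proof}

\subsection{A Game on Trees}

Away from its two ends, the graph looks like the following game.
There is an unlimited supply of roots, each of height $\infty$.
A node of height $h\ge1$ has $\Delta$ children.
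Their labels are a uniformly random arrangement of $m_j$ copies of each $j\in\{1,\dots,r,\infty\}$, independently for different nodes.
A child with label $j$ has height $\min(h-1,j\ell)$, and a node of height $0$ is a leaf.

The player sees neither labels nor heights.
It may \emph{open} a root or a child of an opened node, and learns only whether that node is a leaf.

\begin{lemma}\label{lem:game}
A player that opens at most $Q$ nodes opens a node at depth $r\ell+1$ with probability at most $Q2^{-r}$.
\end{lemma}

\begin{proof}
The \emph{reach} of an opened node is its largest distance to an opened descendant, or $0$ if it has none.
For $0\le j\le r$, let $S_j$ be the set of opened non-root nodes with reach at least $j\ell$.
For $j\ge1$, let $B_j$ consist of the nodes of $S_j$ with label $j$.

At the end of the game, every node of $B_j$ has reach exactly $j\ell$, so none is an ancestor of another.
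The first $\ell$ nodes below it on a longest opened downward path belong to $S_{j-1}$.
Hence
\begin{equation}\label{eqn:disjoint}
|S_{j-1}|\ge\ell\,|B_j| .
\end{equation}

We claim that
\begin{equation}\label{eqn:hazard}
\E|S_j|\le\frac8p\,\E|B_j| .
\end{equation}
When a node enters $S_j$ with $j\ge1$, we announce whether its label is $j$, and call this a \emph{$j$-test}.
Simultaneous tests are made in any fixed order.
An opened node is a leaf exactly when, for some $j$, its ancestor at distance $j\ell$ has label $j$.
That ancestor has been $j$-tested by then.
So the announcements determine everything the player sees.

Consider a $j$-test of a node $z$.
It has passed the tests $1,\dots,j-1$ with negative answers, so its label is at least $j$.
Condition on the history and on which $R_{j-1}$ children of its parent have labels at least $j$.
Those among them that have not been $j$-tested are exchangeable.
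If $f$ siblings are already known to have label $j$, then $z$ has label $j$ with probability at least $(m_j-f)/R_{j-1}$.

Call the test \emph{early} if $f<m_j/2$.
Since $m_j/R_{j-1}\ge p/2$, an early test is positive with conditional probability at least $p/4$.
The expected number of early $j$-tests is therefore at most $\frac4p\E|B_j|$.
A parent with a $j$-test that is not early has at least $m_j/2$ children in $B_j$, and it has at most $R_{j-1}\le\frac2pm_j$ $j$-tests in all.
So the other $j$-tests number at most $\frac4p|B_j|$.
This proves \eqref{eqn:hazard}.

By \eqref{eqn:disjoint} and \eqref{eqn:hazard}, $\E|S_{j-1}|\ge\frac{p\ell}8\E|S_j|\ge2\,\E|S_j|$.
Thus $\E|S_r|\le Q2^{-r}$.
If a node at depth $r\ell+1$ is opened, then its ancestor at depth $1$ lies in $S_r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

The sparsity is at most $\Delta+2=O(\log^2n)$, and the condition number is $O(L^2)=O(\log^2n)$.
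By Lemma~\ref{lem:spectrum}, the two values of $\M_\theta^{-1}(1,1)$ are $2L\lambda/c$ and $5L\lambda/c$.
An estimate of the stated accuracy determines $\theta$.
It suffices to show that an algorithm with $Q\le2^{r/2}$ queries has probability $o(1)$ of querying a vertex of $X_L$, since otherwise its view does not depend on $\theta$.

Reveal for free the layers $X_0,\dots,X_r$ and the edges among them.
A vertex is \emph{seen} if it lies in these layers or its index has appeared in an answer.
We generate the remaining matchings and indices as vertices are queried.
Two events are unlikely.
\begin{enumerate}
\item \emph{A query to an unseen index hits a non-isolated vertex.}
This has probability $O(Q/\sqrt n)=o(1)$.
\item \emph{A newly matched half-edge lands on a seen vertex in a layer $X_i$ with $i>r$.}
At most $17DQ$ half-edges are matched, and at most that many vertices of $X_i$ are seen.
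Unseen vertices have all their half-edges free, so this has probability $O((DQ)^2/16^r)=o(1)$.
\end{enumerate}
Until one of these occurs, every other seen vertex has a unique parent, namely the vertex whose query revealed it.

Call a vertex of $X_{2r}$ a \emph{portal} if none of its ancestors lies in $X_{2r}$.
Call the proper descendants of portals \emph{hidden}.
We tell the algorithm the layer or tree height of every seen vertex that is not hidden.
A vertex of $X_L$ is hidden, and has depth at least $L-2r=r\ell+1$ below its portal.

We couple the exploration below the portals with the game of Lemma~\ref{lem:game}.
The portals are the roots, and the core vertices are the nodes of height $\infty$.
A core vertex has $17D-1=m_\infty$ core neighbors besides its parent, and we give these the label $\infty$.
In the game, assign an integer layer to each node of height $\infty$, starting from $2r$ at the roots.
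Every such node has $16D$ core neighbors in the next layer and $D$ in the previous one, with the directions distributed uniformly among its children of label $\infty$.
The rest of the exploration can be treated as the player's own randomness.
The two processes then agree until (1) or (2) occurs, or one of the following does.
\begin{enumerate}[start=3]
\item \emph{A hidden vertex in layer $r$ is seen.}
In the game, the layers are independent of the player's view, given the labels.
Each step from a core node to a core child goes back a layer with conditional probability at most $D/(17D-1)\le1/16$.
A node at depth $k$ is in layer $r$ only if $k\ge r$ and $(k+r)/2$ of its steps go back.
This has probability at most $2^k16^{-(k+r)/2}\le8^{-r}$.
At most $Q\Delta$ hidden nodes are seen, so the event has probability at most $Q\Delta8^{-r}=o(1)$.
\item \emph{A hidden vertex at depth $r\ell+1$ is queried.}
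By Lemma~\ref{lem:game}, this has probability at most $Q2^{-r}=o(1)$.
\end{enumerate}
If none of the four events occurs, then no vertex of $X_L$ is queried.
For uniformly random $\theta$, the algorithm thus succeeds with probability at most $1/2+o(1)$.
Hence more than $2^{r/2}=2^{\Omega(\sqrt{\log n})}$ queries are needed. \qed

\section{Connections with Stoquastic Hamiltonians}\label{sec:stoquastic}

We write the final ground state as a product of nonnegative contractions applied to the initial one.
The ground energies needed to normalize the factors are estimated along the way.

\begin{proof}[Proof of Theorem~\ref{thm:adiabatic}]
Let $J:=\lceil40\beta^2/\gamma^2\rceil$ and $\xi:=\eps/(20J)$.
For $0\le j\le J$, put $\P_j:=(2\I-\Ham(j/J))/3$.
This matrix is nonnegative and $(d+1)$-sparse, with spectrum in $[1/3,1]$.
Its largest eigenvalue $\lambda_j$ exceeds the others by at least $\gamma/3$.
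The corresponding unit eigenvector $\psi_j$ is the ground state of $\Ham(j/J)$, and we may take $\psi_j\ge0$.

Consecutive ground states are close.
Indeed, $\|(\P_{j-1}-\lambda_{j-1}\I)\psi_j\|\le2\|\P_j-\P_{j-1}\|\le2\beta/(3J)$, so the sine of the angle between $\psi_{j-1}$ and $\psi_j$ is at most $2\beta/(J\gamma)$.
Hence
\[
a_j:=\prod_{i=1}^{j}\psi_{i-1}^{\top}\psi_i\ge1-\frac{4\beta^2}{J\gamma^2}\ge0.9 .
\]

Let $T_1:=\lceil(3/\gamma)\ln(1/\xi)\rceil$.
For $j=1,\dots,J$ we will find a number $\theta_j$ with $\lambda_j\le\theta_j\le\lambda_je^{\xi/T_1}$.
Then $\boldsymbol\Pi_j:=(\P_j/\theta_j)^{T_1}$ satisfies $\|\boldsymbol\Pi_j-\psi_j\psi_j^{\top}\|\le\xi$.
By induction, $\chi_j:=\boldsymbol\Pi_j\cdots\boldsymbol\Pi_1\psi_0$ satisfies
\[
\|\chi_j\|\le1,\qquad \|\chi_j-a_j\psi_j\|\le j\xi\le\eps/20 .
\]

\emph{Finding $\theta_j$.}
Suppose that $\theta_1,\dots,\theta_{j-1}$ are known, and note that $\chi_{j-1}^{\top}\psi_j\ge0.8$.
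Let $T_2:=\lceil3T_1/\xi\rceil$.
For $\theta\ge\lambda_j$, put
\[
\rho:=(\lambda_j/\theta)^{T_2},\qquad y:=\chi_{j-1}^{\top}(\P_j/\theta)^{T_2}\chi_{j-1}.
\]
Then $0.64\rho\le y\le\rho$.
The number $y$ has the form $\psi_0^{\top}\A_1\cdots\A_T\psi_0$, where every factor is nonnegative and has norm at most $1$.
So Theorem~\ref{thm:product} with $C=1$ estimates it within $0.05$.

Start with $\theta=1$.
If the estimate is below $0.15$, then $\rho<0.2/0.64<1/e$.
We replace $\theta$ by $\theta e^{-1/T_2}$, which is still at least $\lambda_j$, and repeat.
Otherwise $\rho\ge0.1>e^{-3}$, and $\theta_j:=\theta$ is as required.
Since $\lambda_j\ge1/3$, this takes $O(T_2)$ estimates.
Taking medians of repetitions makes all $O(JT_2)$ estimates correct with probability at least $1-\eps/4$.

\emph{Sampling.}
Apply Theorem~\ref{thm:product} to
\[
\psi_0^{\top}\boldsymbol\Pi_1\cdots\boldsymbol\Pi_J\,\boldsymbol\Pi_J\cdots\boldsymbol\Pi_1\psi_0=\|\chi_J\|^2\ge1/2,
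\]
with each $\boldsymbol\Pi_j$ expanded into its factors.
The paths with middle vertex $v$ have total value $\chi_J(v)^2$.
By Lemma~\ref{lem:resample} with $R=2^{O(\sqrt q)}\eps^{-2}$, we can sample $v$ from $\chi_J(v)^2/\|\chi_J\|^2$ within total variation distance $\eps/4$.
The unit vector $\chi_J/\|\chi_J\|$ is within $\eps/8$ of $\psi_J$ in Euclidean norm.
So their measurement distributions are within $\eps/8$ in total variation distance, and the total error is below $\eps$.

Every product has $(\beta/(\gamma\eps))^{O(1)}$ factors, which gives the stated running time.
\end{proof}

\end{document}
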